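\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\hG}{\widehat{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Solvable base change and descent]{Solvable base change and descent over function fields, and the reduction of reciprocity to unramified parameters}
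\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we prove solvable base change and descent for split semisimple groups over a global function field whose characteristic does not divide the order of the Weyl group. A Zariski dense Langlands parameter with finite local monodromy is automorphic if and only if it becomes automorphic over a solvable extension. Our proof compares the ordinary and the twisted trace formula class by class and stabilizes neither. As a corollary, Langlands reciprocity for such parameters, with arbitrary tame and wild ramification, follows from its everywhere unramified case.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Formulation of the main result}
Let $K$ be a global function field of characteristic $p$, with ad\`ele ring $\bA$ and absolute Galois group $\Gamma_K$. Let $G$ be a split semisimple group with Weyl group $W$ and dual group $\hG$. We fix a prime $\ell\neq p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. \textbf{We assume throughout that $p$ does not divide $N:=|W|$.}

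A \emph{dense parameter} is a continuous homomorphism $\sigma:\Gamma_K\to\hG(\overline{\mathbb Q}_\ell)$ which is unramified almost everywhere and has Zariski dense image. It has \emph{finite local monodromy} if every inertia group has finite image. This puts no bound on the number of ramified places or on the wild ramification. Let $\A(\sigma)$ be the sum of the irreducible spaces of cusp forms on $G(K)\backslash G(\bA)$ whose Satake parameters agree with $\sigma$ at almost all places. We call $\sigma$ \emph{automorphic} if $\A(\sigma)\neq0$. Langlands reciprocity predicts that this is always the case.

The passage from representations to parameters is known globally \cite{VL18} and, up to semisimplification, locally \cite{GL18,FS21,LH23}. It is best understood in the presence of parahoric fixed vectors. Locally, Li \cite{Li22} identified the Fargues--Scholze parameter of such a representation with its Satake parameter. Globally, Gaitsgory and Raskin \cite{GR25} described the everywhere unramified automorphic forms in terms of parameters. One would like to reach the ramified part of the correspondence from this spherical part. Since local Galois groups are solvable, the classical tool for doing so is cyclic base change together with descent.

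Over function fields this tool has been missing for general $G$. For $GL_n$ it follows from \cite{LL02}. Feng \cite{Fen24} constructed base change of degree $\ell$ modulo $\ell$. In characteristic zero, \cite{BFHKT} treats prime degrees outside a finite set depending on the representation. Everywhere unramified dense parameters are automorphic over some finite extension \cite{BHKT}, which need not be solvable. The closest work is that of Beuzart-Plessis, Harris and Thorne \cite{BHT25}. They descend suitably chosen dense parameters from the unramified case in order to construct supercuspidal representations, but they have to assume a stabilization of the twisted trace formula over function fields. We find a way around the stabilization and obtain the following unconditional result.

\bigskip
\noindent\textbf{Main Theorem.}
{\it Assume that $G$ is simply connected. Let $\sigma$ be a dense parameter with finite local monodromy.

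\noindent\textup{(i)} Let $L/K$ be a finite tower of cyclic extensions, for example a solvable Galois extension. Then $\sigma$ is automorphic if and only if $\sigma|_{\Gamma_L}$ is automorphic.

\noindent\textup{(ii)} If $\sigma$ is automorphic, there is a character of a compact open subgroup of $G(\bA)$ whose eigenspace in $\A(\sigma)$ is a line. In particular, some representation with parameter $\sigma$ occurs in the space of cusp forms with multiplicity exactly one.}
\bigskip

The ramification of $\sigma$ can be killed by a tower of cyclic extensions, and the hypothesis on $G$ can be removed from (i). This gives our first corollary.

\bigskip
\noindent\textbf{Corollary A.}
{\it Part \textup{(i)} holds for every split semisimple $G$. Consequently, if every everywhere unramified dense parameter for $G$ over every finite separable extension of $K$ is automorphic, then so is every dense parameter over $K$ with finite local monodromy.}
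\bigskip

The hypothesis in Corollary A follows from the full support conjecture of Gaitsgory and Raskin \cite[Conjecture 1.3.10]{GR25}. As we recall it, a proof of that conjecture has been announced in \cite{OAI26}. We have not checked that preprint and nothing below uses it.

For base change alone, the condition on the monodromy is not needed.

\bigskip
\noindent\textbf{Corollary B.}
{\it Let $G$ be split semisimple and let $\sigma$ be any automorphic dense parameter. Let $K'/K$ be cyclic of prime degree $d$. Suppose that $d\nmid N$ \textup{(}for example $d=p$\textup{)}, or that $K'/K$ is a constant field extension, or that $K$ contains a primitive $dN$-th root of unity. Then $\sigma|_{\Gamma_{K'}}$ is automorphic.}

\subsection{Overview}
In \S2, we refine the norm map to a correspondence between individual conjugacy classes, rather than stable classes. The refinement is compatible with localization, and we exhibit test functions which match in this finer sense. In \S3, we deduce an identity between a trace on $\A(\sigma)$ and a twisted trace on $\A(\sigma|_{\Gamma_{K'}})$. The unstable terms of the two trace formulas are not shown to vanish. They are shown to be equal, provided that Hecke operators are used only at places which split in a slightly larger cyclic extension. In \S4, we prove the Main Theorem by descending through a tower. In \S5, we treat general $G$ and prove the corollaries.

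\subsection{Sources of the ideas}
The plan of \S4 is due to Harris and to Beuzart-Plessis--Harris--Thorne \cite{BHT25}: start from unramified multiplicity one, use principal series in the wild steps, and use types going back to Rodier \cite{Rod75} in the tame steps. The proof of Lemma \ref{unr} adapts Kottwitz's argument \cite{Kot86}. Matching finer than stable matching occurs there and in Labesse's work \cite{Lab99}. Removing the Eisenstein spectrum with a Hecke operator is an idea of Lindenstrauss and Venkatesh \cite{LV07}, and the test functions at the auxiliary place in \S3 are of the kind used by Flicker and Laumon. What we add is the globally coherent correspondence of \S2.1 and the resulting unconditional trace identity, Theorem \ref{trace}.

\subsection{Conventions, notations and quoted results}\label{conv}
Until \S5, $G$ is simply connected, so $\hG$ is adjoint. We regard $G$ as a group over $\mathbb F_p$, with split torus $T_0$ and opposite Borel subgroups $B=T_0U$ and $B^-$. Let $\kappa:G\to\fc=T_0/W$ be the adjoint quotient. It has a section \cite{Ste65}. ``Regular'' means regular semisimple. If $F$ is a local or global function field, then $H^1(F,G)=1$ \cite{BT87,Har75}.

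Test functions are viewed as measures. For a character $\chi$ of a compact open subgroup $J$, the idempotent $e(J,\chi)$ is $\chi^{-1}$ times the Haar probability measure of $J$. We put $e(J)=e(J,1)$. We write $G(\fa)$ for the principal congruence subgroup of level $\fa$, and $I(\mu)$ for the normalized principal series.

Since $p\nmid N$, the group $G$ has a representation whose trace form on $\fg$ is nondegenerate \cite[I.5.3]{SS70}. Orthogonal projection to $\fg$ gives a $G$-equivariant morphism $\lambda:G\to\fg$ over $\mathbb F_p$ with $\lambda(1)=0$ and $d\lambda_1=\mathrm{id}$. Over a local field it maps $G(\fa)$ bijectively to $\fa\fg$, and it respects Borel subgroups and their unipotent radicals. Let $\ve$ be its inverse. Let $\omega:\fg\to\mathbb G_a$ be the sum of the simple root coordinates. For proper ideals with $(\fa^-)^2\subseteq\fa^+\subseteq\fa^-$, put
\begin{equation}\label{J}
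J(\fa^+,\fa^-)=\ve(\fa^+\fu\oplus\fa^-\fb^-),\qquad \xi=\omega\circ\lambda \pmod{\fa^+\fa^-}.
\end{equation}
We have $\lambda(\ve(X)\ve(Y))=X+Y+Q(X,Y)+\cdots$ with $Q$ bilinear and $T_0$-equivariant. A quadratic term of height one must involve a factor of positive height. Hence $J(\fa^+,\fa^-)$ is a group and $\xi$ is a homomorphism on it.

We write $\sigma_v$ for the semisimplified restriction of $\sigma$ to the Weil group at $v$, and $\sigma|_L$ for $\sigma|_{\Gamma_L}$. We use the following results.

\smallskip
\noindent(F1) Every cuspidal representation $\Pi$ has a global parameter $\rho$ compatible with its Satake parameters \cite{VL18}. At every place, $\rho_v$ is the Fargues--Scholze parameter of $\Pi_v$ \cite{GL18,LH23}. Fargues--Scholze parameters are compatible with parabolic induction and with class field theory \cite[Theorem I.9.6]{FS21}.

\noindent(F2) If $\sigma$ is dense and $\rho$ has the same semisimple Frobenius classes at a set of places of density one, then $\rho$ is conjugate to $\sigma$. This is Chebotarev's theorem together with \cite[Proposition 6.4]{BHKT}. It is enough to have the hypothesis over a finite Galois extension, because the image of an open subgroup under $\sigma$ has trivial centralizer.

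\noindent(F3) If $\sigma$ is dense and inertia at $v$ has finite image, then $\sigma_v$ is pure of weight zero \cite[VII.6]{LL02}.

\noindent(F4) If $\sigma$ is dense and everywhere unramified, the everywhere unramified forms in $\A(\sigma)$ form a space of dimension at most one. This is a consequence of \cite{GR25}; see the section on multiplicity one in \cite{BHT25}.

\noindent(F5) Let $F$ be a local function field whose residue field is large enough. An irreducible representation of $G(F)$ whose parameter is unramified and pure of weight zero is a subquotient of an unramified principal series. Indeed, supercuspidal representations of Levi subgroups are compactly induced \cite{Fin21}, and such a representation with pure parameter has ramified parameter unless the Levi subgroup is a torus \cite[Theorem 1.4]{GHS24}.

\section{The comparison of orbital integrals}

A cyclic extension $K'/K$ of prime degree $d$ is called \emph{liftable} if there is a continuous homomorphism
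\[
c:\Gamma_K\longrightarrow\Z/dN
\]
whose reduction modulo $d$ has kernel $\Gamma_{K'}$. There are three basic examples.
\begin{itemize}
\item If $d\nmid N$, we can take $c$ with kernel $\Gamma_{K'}$.
\item For a constant field extension, we can take the degree modulo $dN$.
\item If $K'=K(y^{1/d})$ and $K$ contains a primitive $dN$-th root of unity, we can take the Kummer character of $y$. It is unramified outside the divisor of $y$.
\end{itemize}
We fix $K'$ and $c$. Let $K_c$ be the fixed field of $\ker c$, and let $\theta\in\Gal(K'/K)$ correspond to $1\in\Z/d$. Let $n(\tau)\in\{0,\dots,dN-1\}$ be the lift of $c(\tau)$. We define an integral $2$-cocycle by
\[
b(\tau,\tau')=\frac{n(\tau)+n(\tau')-n(\tau\tau')}{dN}.
\]

\subsection{A correspondence between conjugacy classes}
Let $F$ be $K$ or a completion of $K$, and put $F'=F\otimes_KK'$. For a sequence $y=(y_i)_{i\in\Z}$ in $G(F^s)$ and $\tau\in\Gamma_F$, put
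\[
(\tau*y)_i=\tau(y_{i-n(\tau)}).
\]
Then $G(F')$ is the group of $d$-periodic sequences fixed by every $\tau*$, and $(\theta g)_i=g_{i+1}$. Twisted conjugation is $\delta\mapsto g^{-1}\delta\theta(g)$. The norm is $\Nm\delta=\delta\theta(\delta)\cdots\theta^{d-1}(\delta)$. The point $\kappa(\Nm\delta)$ lies in $\fc(F)$, and we say that $\delta$ lies over it.

Let $\gamma\in G(F)$ be regular, with centralizer $T$ and $a=\kappa(\gamma)$. The conjugacy classes of $G(F)$ over $a$ are in bijection with $H^1(F,T)$. The class of $x^{-1}\gamma x$ corresponds to the cocycle $x_\tau=\tau(x)x^{-1}$. The group $H^1(F,T)$ is killed by $N$, because $T$ splits over a Galois extension whose group embeds in $W$.

Let $\delta\in G(F')$ lie over $a$. A \emph{frame} for $\delta$ is a sequence $y$ with
\[
y_{i+d}=\gamma y_i,\qquad \delta_i=y_i^{-1}y_{i+1}.
\]
Frames exist and form a torsor under left multiplication by $T(F^s)$. The map $t\mapsto(y_i^{-1}ty_i)_i$ is an $F$-isomorphism from $T$ to the twisted centralizer of $\delta$. Since $\tau*y$ is again a frame, we have $\tau*y=t_\tau y$ with $t_\tau\in T(F^s)$. The relation $\tau*(\tau'*y)=\gamma^{-Nb(\tau,\tau')}\,(\tau\tau')*y$ gives
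\begin{equation}\label{dt}
\partial t=\gamma^{-Nb},\qquad\text{where }\partial t(\tau,\tau')=t_\tau\,\tau(t_{\tau'})\,t_{\tau\tau'}^{-1}.
\end{equation}

\begin{lem}\label{classes}
The map $\delta\mapsto t$ is a bijection from the twisted classes over $a$ to the solutions of \eqref{dt} modulo coboundaries.
\end{lem}

\begin{proof}
If $y$ and $y'$ give the same $t$, then $g=y^{-1}y'$ lies in $G(F')$ and conjugates one element to the other. Conversely, let $t$ solve \eqref{dt}. Take any $y$ with $y_{i+d}=\gamma y_i$, and define periodic sequences $g_\tau$ by $\tau*y=t_\tau yg_\tau$. By \eqref{dt}, $g_\tau$ is a cocycle with values in $\mathrm{Res}_{F'/F}G$. Since $H^1(F',G)=1$, we can multiply $y$ on the right by a periodic sequence so that $g_\tau=1$. Then $\delta_i=y_i^{-1}y_{i+1}$ defines the required element.
\end{proof}

We call $\gamma$ \emph{neutral} if there is a cochain $s:\Gamma_F\to T(F^s)$ with $\partial s=\gamma^{-b}$. This depends only on $a$. In that case $s^N$ solves \eqref{dt}. Its class does not depend on $s$, because $N$ kills $H^1(F,T)$. We write
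\[
\delta\sim\gamma
\]
if $\delta$ corresponds to $s^N$. Replacing $y$ by $x^{-1}y$, we see that $\delta\sim x^{-1}\gamma x$ if and only if $\delta$ corresponds to $s_\tau^Nx_\tau$. Thus, for neutral $a$, the relation $\sim$ is a bijection between the twisted classes and the conjugacy classes over $a$.

The next proposition is what replaces stabilization.

\begin{prop}\label{global}
Let $a\in\fc(K)$ be regular and neutral at every place. There is a bijection between the twisted classes of $G(K')$ over $a$ and the conjugacy classes of $G(K)$ over $a$ such that corresponding classes are related by $\sim$ at every place.
\end{prop}

\begin{proof}
Choose $\gamma\in G(K)$ over $a$. Let $E_0$ be the splitting field of its centralizer $T$, and put $E=E_0K_c$. For each place, inflation $H^2(E_w/K_v,T(E_w))\to H^2(K_v,T)$ is injective by Hilbert's Theorem 90. Hence $\gamma^{-b}$ is trivial in
\[
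H^2(E/K,T(\bA_E))=\bigoplus_vH^2(E_w/K_v,T(E_w)).
\]
Write $\gamma^{-b}=\partial s$ with $s$ valued in $T(\bA_E)$. Then $s$ is a cocycle modulo $T(E)$.

The first cohomology of id\`ele class groups vanishes. By inflation--restriction,
\[
H^1(E/K,T(\bA_E)/T(E))=H^1(E_0/K,T(\bA_{E_0})/T(E_0)),
\]
and this group is killed by $N$. So $s^N$ is the product of an ad\`elic coboundary and a cochain $t$ valued in $T(E)$. This $t$ solves \eqref{dt} over $K$ and is equivalent to $s^N$ at every place. By Lemma \ref{classes}, multiplication by $t$ on $H^1(K,T)$ is the desired bijection.
\end{proof}

\subsection{Matching test functions}
Now let $F=K_v$, with uniformizer $\varpi$. We normalize orbital integrals $O_\gamma$ and twisted orbital integrals $TO_\delta$ by the same Haar measure on $T(F)$. We say that $f'$ on $G(F')$ \emph{matches} $f$ on $G(F)$ if two conditions hold:
\begin{itemize}
\item $TO_\delta(f')=O_\gamma(f)$ whenever $\delta\sim\gamma$;
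\item all these integrals vanish over regular points which are not neutral.
\end{itemize}

If $v$ splits in $K_c$, then $n$ and $b$ vanish on $\Gamma_F$. So $\delta\sim\gamma$ means that $\delta_0\cdots\delta_{d-1}$ is conjugate to $\gamma$ in $G(F)$. The usual change of variables gives:
\begin{equation}\label{split}
f_0\otimes\cdots\otimes f_{d-1}\quad\text{matches}\quad f_0*\cdots*f_{d-1}.
\end{equation}

\begin{lem}\label{unr}
Suppose that $c$ is unramified at $v$. Then $e(G(\cO_{F'}))$ matches $e(G(\cO_F))$. Moreover, let $J=J(\fa^+,\fa^-)$ and $J'=J(\fa^+\cO_{F'},\fa^-\cO_{F'})$, and let $\psi$ be a character of $F/\fa^+\fa^-$. Then $e(J',\psi\circ\Tr\circ\,\xi)$ matches $e(J,\psi\circ\xi)$.
\end{lem}

\begin{proof}
We treat the first case as $J=G(\cO_F)$ and $\xi=0$. Let $\breve J$ be the corresponding subgroup over the completed maximal unramified extension $\breve F$. Lang's theorem applies to it. Put $j=n(\Fr)$.

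If $\gamma$ is not bounded, all the integrals over $\kappa(\gamma)$ vanish. So let $\gamma$ be bounded. Choose a multiple $m$ of $dN$ such that $\gamma^{jm/dN}$ lies in the parahoric subgroup of $T(F)$. By Lang's theorem there is $u\in T(\breve F)$ with $\Fr^m(u)=\gamma^{-jm/dN}u$. For $\tau=\Fr^k$, put
\[
s_\tau=\gamma^{(jk-n(\tau))/dN}\,\tau(u)u^{-1}.
\]
Then $\partial s=\gamma^{-b}$ and $s_{\Fr^m}=1$. So $s$ is a cochain for the unramified extension of degree $m$, and $\gamma$ is neutral.

Let $\delta\sim\gamma$, and take a frame $y'$ with $\tau*y'=s_\tau^Ny'$. It is defined over that extension. Then $y=u^{-N}y'$ satisfies
\[
y_{i+d}=\gamma y_i,\qquad \delta_i=y_i^{-1}y_{i+1},\qquad \Fr(y_i)=y_{i+j}.
\]
By Lang's theorem, $G(F')/J'$ is the set of periodic sequences $g$ in $G(\breve F)/\breve J$ with $\Fr(g_i)=g_{i+j}$. The condition $g^{-1}\delta\theta(g)\in J'$ says that $y_ig_i$ does not depend on $i$. This common value is fixed by $\gamma$ and by $\Fr$. We obtain a $T(F)$-equivariant bijection from the cosets $gJ'$ with $g^{-1}\delta\theta(g)\in J'$ to the cosets $xJ\in G(F)/J$ with $x^{-1}\gamma x\in J$.

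For corresponding representatives, write $g_i=y_i^{-1}xk_i$ with $k_i\in\breve J$. Then $g^{-1}\delta\theta(g)=(k_i^{-1}k_{i+1})_i$, and $g_d=g_0$ gives $k_d=x^{-1}\gamma x\,k_0$. Hence $\Tr\xi(g^{-1}\delta\theta(g))=\xi(x^{-1}\gamma x)$. So the two orbital integrals agree term by term.
\end{proof}

\begin{lem}\label{tu}
Let $\gamma$ be regular with centralizer $T$. If $\delta\in T(F')$ is topologically unipotent and $\Nm\delta=\gamma$, then $\gamma$ is neutral and $\delta\sim\gamma$.
\end{lem}

\begin{proof}
Any $\delta\in T(F')$ has the frame with $y_0=1$. The resulting cochain $t(\delta)$ is multiplicative in $\delta$ and satisfies $\partial t(\delta)=(\Nm\delta)^{-Nb}$. Since $p\nmid N$, we can write $\delta=\delta'^N$ with $\delta'\in T(F')$. Then $s=t(\delta')$ satisfies $\partial s=\gamma^{-b}$ and $s^N=t(\delta)$.
\end{proof}

\begin{lem}\label{tame}
Suppose that $d\ne p$. Let $J'\subset G(F')$ be a $\theta$-stable open pro-$p$ subgroup, with a $\theta$-invariant character $\chi'$. Put $J=J'\cap G(F)$, and let $\chi$ be the character of $J$ with $\chi^d=\chi'|_J$. Then $e(J',\chi')$ matches $e(J,\chi)$.
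\end{lem}

\begin{proof}
All the integrals over $\kappa(\gamma)$ vanish unless $\gamma$ is topologically unipotent. In that case let $h$ be its $d$-th root in the closure of $\gamma^{\Z}$. By Lemma \ref{tu}, $h\sim\gamma$.

Suppose that $g^{-1}(h\theta)g\in J'\theta$ in $G(F')\rtimes\langle\theta\rangle$. The element $g^{-1}\theta g$ is a limit of powers of $g^{-1}(h\theta)g$, so it lies in $J'\theta$. It has order $d$, so it is $J'$-conjugate to $\theta$ by Sylow's theorem. Therefore $g\in G(F)J'$. For $x\in G(F)$, the conditions $x^{-1}hx\in J$ and $x^{-1}\gamma x\in J$ are equivalent, and then $\chi'(x^{-1}hx)=\chi(x^{-1}\gamma x)$. Again the two integrals agree term by term.
\end{proof}

For the remaining lemmas we recall Weyl's integration formula. Let $\mathcal C$ and $\mathcal C'$ be the spaces of regular conjugacy classes and of regular twisted classes. Both map to $\fc(F)$ by local isomorphisms. The push-forward of $f$ to $\mathcal C$ has the locally constant density $O_\gamma(f)$ with respect to $|D(\gamma)|d\gamma$. The push-forward of $f'$ to $\mathcal C'$ has density $TO_\delta(f')$ with respect to the same measure, transported through $\fc(F)$. No constant appears. Indeed, over $F^s$ the substitution $\delta\mapsto(\delta_0\cdots\delta_{d-1},\delta_1,\dots,\delta_{d-1})$ preserves invariant volume forms and turns the twisted situation into the product of the ordinary one with $G^{d-1}$.

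\begin{lem}\label{small}
For any $d$ and $v$, put $\fa'=\varpi^m\cO_{F'}$. If $m$ is large, then $e(G(\fa'))$ matches $e(G(\Tr\fa'))$.
\end{lem}

\begin{proof}
For small $X\in\fg(F)$ and scalars $\alpha\neq0$ and $\alpha'$, the element $\ve(\alpha X)$ centralizes its own image $\alpha X$ under $\lambda$. So it commutes with $\ve(\alpha'X)$. Choose $\beta\in F'$ of trace $1$. Then the $\theta$-conjugates of $\ve(\beta X)$ commute with each other. Hence $\Nm\ve(\beta X)$ lies in $G(F)$ and commutes with $\ve(\beta X)$.

We have $\fg(F')=\beta\fg(F)\oplus(\theta-1)\fg(F')$. By the implicit function theorem, every $\delta$ near $1$ can be written as $g^{-1}\ve(\beta X)\theta(g)$, with $g$ and $X$ analytic in $\delta$. Put $h(\delta)=\Nm\ve(\beta X)$. Then $\kappa\circ h=\kappa\circ\Nm$ and $dh_1=\Tr$. By Lemma \ref{tu}, $\delta\sim h(\delta)$ whenever $h(\delta)$ is regular.

For large $m$, the map $Y\mapsto\varpi^{-m}\lambda h\ve(\varpi^mY)$ from $\cO_{F'}\fg$ to $\Tr(\cO_{F'})\fg$ is a restricted power series which is congruent modulo $\varpi$ to the linear surjection $\Tr$. By Hensel's lemma it is surjective and preserves Haar probability measures. Thus $h_*e(G(\fa'))=e(G(\Tr\fa'))$.

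So $h$ induces a continuous surjection from the regular twisted classes meeting $G(\fa')$ to the regular classes meeting $G(\Tr\fa')$. It is given by $\sim$, hence is injective. It lies over $\fc(F)$ and respects the two push-forward measures. The densities therefore agree. On all other classes both integrals vanish.
\end{proof}

\begin{lem}\label{ps}
Let $\mu$ be a character of $T_0(F)$. Let $\theta$ act on $I(\mu\circ\Nm)$ by $\phi\mapsto\phi\circ\theta^{-1}$.

\noindent\textup{(1)} If $f'$ matches $f$, then $\tr\bigl(I(\mu\circ\Nm)(f')\,\theta\bigr)=\tr I(\mu)(f)$.

\noindent\textup{(2)} There is a matching pair with $\tr I(\mu)(f)\neq0$ such that $\tr\pi(f)=0$ for every admissible $\pi$ whose Jacquet module $\pi_U$ is zero.
\end{lem}

\begin{proof}
Since $H^1(F,T_0)=0$, there is one class and at most one twisted class over a regular $t\in T_0(F)$. If the twisted class exists, it contains an element $\delta_t\in T_0(F')$ of norm $t$. By the formulas for induced characters (see \cite{Lem17} for the twisted one), the two sides of (1) are the integrals of $|D(t)|^{1/2}\mu(t)$ against $TO_{\delta_t}(f')$ and against $O_t(f)$. This proves (1).

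For (2), let $z\in T_0(F)$ be a $dN$-th power which strictly contracts $U$. Let $\fa$ be so small that $T_0(\fa)$ lies in $\ker\mu$ and consists of norms from the completion of $K_c$. Let $f$ be the translate of $e(G(\fa))$ by $z$. By \cite{Cas77}, its support consists of conjugates of elements of $zT_0(\fa)$, and $\tr\pi(f)$ is the trace of $z$ on the $T_0(\fa)$-invariants of $\pi_U$. For $\pi=I(\mu)$ this is nonzero after replacing $z$ by a suitable power.

The elements of $zT_0(\fa)$ are regular and neutral. Since $\kappa\circ\Nm$ is a submersion over the regular locus, some $f'$ supported over them has the same push-forward to $\fc(F)$ as $f$. This $f'$ matches $f$.
\end{proof}

\section{A simple version of the Main Theorem: Base change}

We keep the liftable extension $K'/K$. Let $\sigma$ be any dense parameter, not necessarily automorphic. Let $S$ be a finite set of places outside which $\sigma$ and $c$ are unramified. We write $\A_K$ and $\A_{K'}$ for the subspaces of $\A(\sigma)$ and $\A(\sigma|_{K'})$ of forms which are spherical at all places not above $S$. They are admissible semisimple representations of the groups of points above $S$. The operator $\Theta\phi=\phi\circ\theta^{-1}$ preserves $\A_{K'}$.

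\begin{thm}\label{trace}
If $f'_v$ matches $f_v$ for every $v\in S$, then
\[
\tr(f_S\mid\A_K)=\tr(f'_S\,\Theta\mid\A_{K'}).
\]
\end{thm}

\begin{proof}
\emph{Step 1: an auxiliary place.} By density and Chebotarev's theorem, there is a place $u\notin S$ which splits in $K_c$ and whose Frobenius class under $\sigma$ has trivial stabilizer in $W$. The corresponding unramified character $\mu_u$ is unitary by (F3), so $I(\mu_u)$ is irreducible. By (F1), it is the only representation with Iwahori-fixed vectors and parameter $\sigma_u$. This is the split case of \cite{Li22}.

Let $\mathcal I$ be the Iwahori subgroup at $u$. Let $z=\nu(\varpi_u)$, where $\nu$ is a strictly dominant cocharacter which is orthogonal to no $W$-conjugate of a fundamental weight. Let $h_k$ be the characteristic measure of $\mathcal Iz^k\mathcal I$, with $\vol\mathcal I=1$. Then $h_k$ is the $k$-th power of the invertible element $h_1$. So $t_k=\tr I(\mu_u)(h_k)$ is nonzero for infinitely many $k$.

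Fix levels over $K$ and $K'$ which are Iwahori above $u$, are small enough for $f_S$ and $f'_S$ above $S$, and are hyperspecial elsewhere.

\emph{Step 2: a Hecke projector.} Let $\Sigma$ be the set of places outside $S\cup\{u\}$ which split in $K_c$. Let $\cH$ and $\cH'$ be the spherical Hecke algebras at the places of $K$ and of $K'$ above $\Sigma$. Convolution gives a surjection $\mathrm{bc}:\cH'\to\cH$. Let $\eta$ be the character of $\cH$ defined by $\sigma$. Then $\eta\circ\mathrm{bc}$ is the character defined by $\sigma|_{K'}$. The places of $K_c$ above $\Sigma$ have density one. By (F1) and (F2), the cuspidal $\eta$-eigenspace of our level is the subspace of $\A(\sigma)$ of that level.

The orthogonal complement of the cusp forms in $L^2$ of our level is topologically spanned by pseudo-Eisenstein series attached to finitely many families $\{\pi\otimes\chi\}$ \cite[II.2.4]{MW95}. Here $\pi$ is cuspidal on a proper Levi subgroup and $\chi$ runs through a complex torus $X$ of unramified characters. On such a family $\cH$ acts through a homomorphism $\cH\to\cO(X)$. This homomorphism is finite, as is already its restriction to a single place.

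If $\eta$ vanished on its kernel, then $\eta$ would be the eigencharacter of some $\pi\otimes\chi$. The parameter of $\pi\otimes\chi$ would have $\ell$-adic units as Frobenius eigenvalues, so it would be a Galois representation into a proper Levi subgroup of $\hG$. By (F2) it would be conjugate to $\sigma$, which is absurd.

The cusp forms of our level have finite dimension. Hence some element of $\cH$ with $\eta$-value $1$ acts on $L^2$ of our level as the orthogonal projector onto the forms in $\A(\sigma)$. The same holds over $K'$. Multiplying the element over $K'$ by a preimage of the element over $K$, we obtain $P\in\cH'$ such that both $P$ and $\mathrm{bc}(P)$ act as these projectors.

We define global test functions, with the unit elements at all remaining places:
\[
f=f_S\otimes h_k\otimes\mathrm{bc}(P),\qquad
f'=f'_S\otimes\bigl(h_k\otimes e(\mathcal I)^{\otimes(d-1)}\bigr)\otimes P.
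\]
The operators $R(f)$ and $R(f')\Theta$ have finite rank, and their kernels are sums of products of cusp forms. By Step 1, and since $\theta$ permutes the $d$ places above $u$ cyclically,
\begin{equation}\label{spec}
\tr R(f)=t_k\,\tr(f_S\mid\A_K),\qquad \tr R(f')\Theta=t_k\,\tr(f'_S\Theta\mid\A_{K'}).
\end{equation}
The left sides are the integrals of $\sum_\gamma f(x^{-1}\gamma x)$ and of $\sum_\delta f'(x^{-1}\delta\theta(x))$ over the two automorphic quotients.

\emph{Step 3: only regular elliptic classes occur.} Let $a\in\fc(K)$ lie under a contributing $\gamma$ or $\delta$. Every element of $\mathcal Iz^k\mathcal I$ is conjugate to an element of $z^kT_0(\cO_u)$ \cite{Cas77}. So $a$ is regular.

Let $\gamma\in G(K)$ lie over $a$, with centralizer $T$, and suppose that $T$ is isotropic. The Galois group acts on its characters through a subgroup of $W$ which fixes a nonzero vector. Such a subgroup fixes a $W$-conjugate $\alpha$ of a fundamental weight. Then $\alpha(\gamma)\in K^\times$. Its valuation at $u$ is $k$ times a nonzero integer. Away from $u$, the point $a$ lies in a compact set which does not depend on $k$. So the other valuations of $\alpha(\gamma)$ are bounded independently of $k$, and they vanish outside a fixed finite set. For large $k$ this contradicts the product formula.

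We fix a large $k$ with $t_k\ne0$. Then $T$ is anisotropic for every contributing $a$.

\emph{Step 4: comparison.} Finitely many $a$ contribute, because $\fc(K)$ is discrete in $\fc(\bA)$. Finitely many classes over each $a$ contribute. Indeed, at almost all places the integral points over $a$ form one orbit by Lang's theorem, and the localization map on $H^1(K,T)$ has finite fibres. We may therefore integrate term by term:
\[
\tr R(f)=\sum_{\{\gamma\}}\vol\bigl(T(K)\backslash T(\bA)\bigr)\,O_\gamma(f),\qquad
\tr R(f')\Theta=\sum_{\{\delta\}}\vol\bigl(T(K)\backslash T(\bA)\bigr)\,TO_\delta(f').
\]
Write $P$ as a sum of pure tensors. For each of them the local components match at every place. This holds by hypothesis in $S$, by \eqref{split} in $\Sigma\cup\{u\}$, and by Lemma \ref{unr} elsewhere. So a point $a$ contributes to neither sum unless it is neutral everywhere. If it is, Proposition \ref{global} identifies its contributions to the two sums term by term. The theorem now follows from \eqref{spec}.
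\end{proof}

\begin{prop}\label{lift}
If $\A_K\neq0$, then $\A_{K'}\neq0$.
\end{prop}

\begin{proof}
Apply Theorem \ref{trace} to the pairs of Lemma \ref{small}. The left side is the dimension of the fixed vectors of an arbitrarily small open subgroup, which is positive.
\end{proof}

\section{Proof of the Main Theorem}

In this section $\sigma$ is dense and has finite local monodromy. We build a tower which kills its ramification and then come down the tower in three stages. For a field $E$ in the tower, $\A_E$ denotes the forms in $\A(\sigma|_E)$ which are spherical at the places not above $S$.

\subsection{The tower}
Let $w$ be a place of a finite separable extension $E/K$. We say that $E$ is \emph{prepared} at $w$ if three conditions hold:
\begin{itemize}
\item the residue field is large enough for (F5);
\item the image of inertia under $\sigma_w$ is a $p$-group;
\item the Zariski closure of the image of $\sigma_w$ is the product of a torus and a finite $p$-group which commutes with it.
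\end{itemize}
This property passes to finite extensions.

Every place $v$ of $K$ becomes prepared over a finite tame extension of $K_v$, and over an unramified one if $\sigma$ is unramified at $v$. Indeed, the Zariski closure $H$ of the image of $\sigma_v$ has a torus $H^0$ as identity component. This torus commutes with the image $Q$ of wild inertia. It suffices to kill the finite tame quotient $H/QH^0$ and the image of inertia modulo $Q$, and to enlarge the residue field.

\begin{lem}\label{irr}
If $E$ is prepared at $w$, then $\sigma_w$ is the parameter of a unitary character $\mu_w$ of $T_0(E_w)$, and $I(\mu_w)$ is irreducible.
\end{lem}

\begin{proof}
The centralizer of the torus is a Levi subgroup of $\hG$, whose Weyl group has order prime to $p$. So the $p$-group lies in a maximal torus of this Levi subgroup and has connected centralizer there \cite[II.5]{SS70}. This gives $\mu_w$, which is unitary by (F3). The connectedness means that the stabilizer of $\mu_w$ in $W$ is generated by the reflections $s_\alpha$ with $\mu_w\circ\alpha^\vee=1$. Hence the $R$-group is trivial and $I(\mu_w)$ is irreducible \cite{Key82}.
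\end{proof}

Let $S$ be a finite set of places containing those where $\sigma$ ramifies. A \emph{good tower} for $(\sigma,S)$ is a chain
\[
K=K_0\subset\cdots\subset K_r=M=L_0\subset\cdots\subset L_s=L
\]
of liftable cyclic extensions of prime degree, with characters $c$ unramified outside $S$, such that:

\noindent(a) $M/K$ is Galois, and each $K_{i+1}/K_i$ is a constant field extension or has degree different from $p$;

\noindent(b) $M$ is prepared at every place above $S$;

\noindent(c) each $L_{i+1}/L_i$ has degree $p$, and $\sigma|_L$ is everywhere unramified.

\begin{lem}\label{tower}
Let $K'/K$ be any cyclic extension of prime degree $d$, and let $S_0$ be a finite set of places. There are a finite set $S\supseteq S_0$ and good towers for $(\sigma,S)$ and $(\sigma|_{K'},S)$ which end in the same field.
\end{lem}

\begin{proof}
Choose $x\in K$ which is a uniformizer wherever $\sigma$ ramifies. Choose $e$ prime to $p$ and a finite field $k_0$ such that $Kk_0(x^{1/e})$ is prepared above these places. We also require that $k_0$ contain the $eN$-th roots of unity, and the $dN$-th roots of unity if $d\neq p$. In the latter case write $K'k_0=Kk_0(y^{1/d})$.

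We next kill the remaining ramification over $K'k_0(x^{1/e})$. At each ramified place, some root composed with $\sigma_w$ is a character whose restriction to the units has order $p^j>1$. Extend this restriction by $1$ on a uniformizer and raise it to the power $p^{j-1}$. The result defines a local extension of degree $p$ over which the image of inertia is strictly smaller. By weak approximation, one global Artin--Schreier extension realizes all these local extensions. Repeating, we reach a field $L^0$ over which $\sigma$ is everywhere unramified.

Let $S$ contain $S_0$, the places where $\sigma$ or $L^0/K$ ramifies, and the places below the divisors of $x$ and $y$. Now choose a finite field $k\supseteq k_0$ such that $Kk(x^{1/e})$ is prepared above all of $S$. Put $L=L^0k$.

For $K'$, take $M=K'k(x^{1/e})$. It is reached by constant field extensions followed by Kummer extensions. If $d\neq p$, the same $M$ serves for $K$, with the additional Kummer step $Kk\subseteq K'k$. If $d=p$, take $M=Kk(x^{1/e})$ for $K$, and count $M\subseteq K'M$ among the steps of degree $p$. Trivial steps are omitted. Every step is one of the three examples at the beginning of \S2.
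\end{proof}

Fix a good tower. Let $m$ be the dimension of the space of everywhere unramified forms in $\A(\sigma|_L)$. By (F4), $m$ is $0$ or $1$. For $E=L_i$, put $I_E=\bigotimes_wI(\mu_w)$, where $w$ runs through the places of $E$ above $S$. This representation is irreducible by Lemma \ref{irr}.

\subsection{An everywhere unramified parameter}\label{top}
By (F1), (F3), (F5) and Lemma \ref{irr}, every irreducible constituent of $\A_L$ is isomorphic to $I_L$. This representation has a line of spherical vectors. Hence $\A_L\cong I_L^{\oplus m}$.

\subsection{A parameter which is prepared at every place of $S$}

\begin{prop}\label{wild}
We have $\A_{L_i}\cong I_{L_i}^{\oplus m}$ for every $i$.
\end{prop}

\begin{proof}
We use descending induction, starting from \S\ref{top}. Put $E=L_i$ and $E'=L_{i+1}$. If $m=0$, then $\A_E=0$ by Proposition \ref{lift}.

Let $m=1$. The characters defining $I_{E'}$ are the $\mu_w\circ\Nm$. By Schur's lemma, $\Theta$ acts on $\A_{E'}\cong I_{E'}$ as a $p$-th root of unity $\zeta$ times the operator of Lemma \ref{ps}. That lemma and Theorem \ref{trace} give
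\begin{equation}\label{zeta}
\tr(f_S\mid\A_E)=\zeta\,\tr(f_S\mid I_E)
\end{equation}
whenever each component of $f_S$ belongs to a matching pair.

First use Lemma \ref{ps}(2) at every place above $S$. We find a constituent of $\A_E$ all of whose components above $S$ have a nonzero Jacquet module along $U$. By (F1), this constituent is $I_E$.

Next use Lemma \ref{small}. Then \eqref{zeta} says that $\dim\A_E^J=\zeta\dim I_E^J$ for arbitrarily small open subgroups $J$. So $\zeta=1$, and $\A_E$ has no other constituent.
\end{proof}

\subsection{Any parameter with finite local monodromy}
Below $M$ we no longer know the local representations. We follow a single line of vectors instead.

\begin{lem}\label{rankone}
Let $F$ be a local function field with maximal ideal $\fp$. Let $j\geq2$ and $j'\in\{j,j+1\}$. Let $\psi$ be a character of $F$ which is trivial on $\fp^{j+j'}$ but not on $\fp^{j+j'-1}$. Put $J=J(\fp^{j'},\fp^{j})$. If $\mu$ is trivial on $T_0(\fp^j)$, then $e(J,\psi\circ\xi)$ has rank one on $I(\mu)$.
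\end{lem}

\begin{proof}
By Mackey's formula, the rank is the number of $J$-orbits of Borel subgroups $B'$ of $G_F$ such that $\psi\circ\xi$ is trivial on $J\cap B'$. With $\Lambda=\fp^{j'}\fu\oplus\fp^j\fb^-$, this condition reads
\[
\omega(\Lambda\cap\fb')\subseteq\fp^{j+j'}.
\]
It holds for $B^-$.

Conversely, suppose that it holds for $B'$. Since $\Lambda\supseteq\fp^{j'}\fg$, the form $\omega$ vanishes on the reduction of $\fb'$ modulo $\fp$. Under the trace form, $\omega$ is a regular nilpotent element $Y\in\fb^-$, and $Y$ lies in only one Borel subalgebra. So $B'=\ve(X)B^-\ve(X)^{-1}$ for some $X\in\fp\fu$.

Suppose that $X$ has valuation $i<j'$. Over the residue field, $\mathrm{ad}(Y)$ is injective on $\fu$, since $p\nmid N$ \cite{Spr66}. Its image lies in $\fb$, which is dual to $\fb^-$. Hence there is $Z\in\fp^j\fb^-$ such that $\omega([X,Z])$ has valuation exactly $i+j$. The element $\Ad(\ve(X))Z$ lies in $\Lambda\cap\fb'$, and its image under $\omega$ also has valuation $i+j<j+j'$. This is a contradiction. So $\ve(X)\in J$, and there is exactly one orbit.
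\end{proof}

For each $v\in S$, choose a character $\psi_v$ of $K_v$ of very large conductor. At each place of $M$ above $v$, the character $\psi_v\circ\Tr$ determines integers $j,j'$ as in Lemma \ref{rankone}. These give ideals $\fa^+\subseteq\fa^-$ of the ring of integers of $M\otimes K_v$, which are stable under $\Gal(M/K)$. Let $\fa_i^{\pm}$ be their intersections with $K_i\otimes K_v$, and put
\[
e_i=\bigotimes_{v\in S}e\bigl(J(\fa_i^+,\fa_i^-),\ \psi_v\circ\Tr_{K_i/K}\circ\,\xi\bigr).
\]
The characters are well defined. Indeed, $M/K_i$ is tamely ramified, so $\fa_i^+\fa_i^-\subseteq\Tr_{M/K_i}(\fa^+\fa^-)$.

\begin{prop}\label{line}
We have $\dim e_i\A_{K_i}=m$ for every $i$.
\end{prop}

\begin{proof}
For $i=r$ this follows from Proposition \ref{wild} and Lemma \ref{rankone}. Assume it for $i+1$.

The components of $e_{i+1}$ match those of $e_i$. For a constant field extension this is Lemma \ref{unr}, because the Galois-stable ideals $\fa_{i+1}^\pm$ are then generated by $\fa_i^\pm$. For a step of degree $d\ne p$ it is Lemma \ref{tame}, because the trace is multiplication by $d$ on $K_i\otimes K_v$.

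The idempotent $e_{i+1}$ commutes with $\Theta$. So Theorem \ref{trace} gives
\[
\dim e_i\A_{K_i}=\tr(\Theta\mid e_{i+1}\A_{K_{i+1}}).
\]
The right side is $0$ if $m=0$, and is a root of unity if $m=1$. The left side is a nonnegative integer, so it equals $m$.
\end{proof}

\subsection{Conclusion of the proof}
For any good tower, we have shown that
\begin{equation}\label{equiv}
\A_K\neq0\quad\Longleftrightarrow\quad m=1.
\end{equation}
The implication from left to right follows from Proposition \ref{lift}, applied to each step, and from \S\ref{top}. The converse follows from Proposition \ref{line}.

For (i), we may assume that the extension is a cyclic extension $K'/K$ of prime degree. Suppose that $\sigma$ or $\sigma|_{K'}$ is automorphic. Choose $S_0$ such that a nonzero form in the corresponding space is spherical outside $S_0$. The two towers of Lemma \ref{tower} end in the same field, so they have the same $m$. Applying \eqref{equiv} to both towers, we see that both parameters are automorphic.

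In this situation, Proposition \ref{line} says that $e_0\A_K$ is a line. This proves (ii). \qed

\section{Base change and reciprocity: General case}

Now let $G$ be any split semisimple group, with simply connected cover $G_{sc}$. For a dense parameter $\sigma$, let $\bar\sigma$ be its projection to the adjoint group of $\hG$. It is a dense parameter for $G_{sc}$.

\begin{lem}\label{isog}
The parameter $\sigma$ is automorphic if and only if $\bar\sigma$ is.
\end{lem}

\begin{proof}
A suitable translate of a nonzero form in $\A(\sigma)$ pulls back to a nonzero form in $\A(\bar\sigma)$.

Conversely, let $\Pi_{sc}$ be cuspidal with parameter $\bar\sigma$. Choose a $z$-extension $1\to Z\to\widetilde G\to G\to1$ with $Z$ a split torus. The derived group of $\widetilde G$ is $G_{sc}$. By \cite{LS19}, $\Pi_{sc}$ occurs in the restriction of a cuspidal representation $\Pi$ of $\widetilde G(\bA)$. After a twist, we may assume that the central character of $\Pi$ has finite order.

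By (F2), the global parameter of $\Pi$ projects to a conjugate of $\bar\sigma$. So it differs from a conjugate of $\sigma$ by a character with values in the centre of the dual group of $\widetilde G$. This centre is the torus dual to $\widetilde G/G_{sc}$. By class field theory, a twist of $\Pi$ therefore has the Satake parameters of $\sigma$. These lie in $\hG$, so the central character of this twist is trivial on $Z(K_v)$ for almost all $v$, hence on $Z(\bA)$. Thus the twist descends to a cuspidal representation of $G(\bA)$.
\end{proof}

\begin{proof}[Proof of Corollary A]
The first assertion follows from the Main Theorem and Lemma \ref{isog}. For the second, the construction in Lemma \ref{tower} gives a tower of cyclic extensions over which $\sigma$ is everywhere unramified. That construction also applies when $\hG$ is not adjoint, with characters of its maximal torus in place of roots. The restriction of $\sigma$ is automorphic by hypothesis, and hence so is $\sigma$.
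\end{proof}

\begin{proof}[Proof of Corollary B]
In each of the three cases $K'/K$ is liftable. Apply Proposition \ref{lift} to $\bar\sigma$, with $S$ large enough, and then Lemma \ref{isog}.
\end{proof}

\begin{rmk}
We do not prove the unramified case of reciprocity, and we do not prove descent for parameters with nontrivial unipotent monodromy. Such monodromy survives every finite extension, so the top of the tower would need analogues of (F4) and (F5) at Iwahori level. Theorem \ref{trace} itself holds for these parameters.
\end{rmk}

\begin{thebibliography}{BFHKT}

\bibitem[BHT25]{BHT25} R. Beuzart-Plessis, M. Harris, J. Thorne, \emph{Inductive construction of supercuspidal $L$-packets}, arXiv:2502.20611.

\bibitem[BFHKT]{BFHKT} G. B\"ockle, T. Feng, M. Harris, C. Khare, J. Thorne, \emph{Cyclic base change of cuspidal automorphic representations over function fields}, Compos. Math. 160 (2024).

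\bibitem[BHKT]{BHKT} G. B\"ockle, M. Harris, C. Khare, J. Thorne, \emph{$\hG$-local systems on smooth projective curves are potentially automorphic}, Acta Math. 223 (2019).

\bibitem[BT87]{BT87} F. Bruhat, J. Tits, \emph{Groupes alg\'ebriques sur un corps local III}, J. Fac. Sci. Univ. Tokyo 34 (1987).

\bibitem[Cas77]{Cas77} W. Casselman, \emph{Characters and Jacquet modules}, Math. Ann. 230 (1977).

\bibitem[FS21]{FS21} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, Ast\'erisque 466 (2026).

\bibitem[Fen24]{Fen24} T. Feng, \emph{Smith theory and cyclic base change functoriality}, Forum Math. Pi 12 (2024).

\bibitem[Fin21]{Fin21} J. Fintzen, \emph{Types for tame $p$-adic groups}, Ann. of Math. 193 (2021).

\bibitem[GR25]{GR25} D. Gaitsgory, S. Raskin, \emph{Geometric Langlands in positive characteristic from characteristic zero}, arXiv:2508.02237.

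\bibitem[GHS24]{GHS24} W. T. Gan, M. Harris, W. Sawin, with an appendix by R. Beuzart-Plessis, \emph{Local parameters of supercuspidal representations}, Forum Math. Pi 12 (2024).

\bibitem[GL18]{GL18} A. Genestier, V. Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.

\bibitem[Har75]{Har75} G. Harder, \emph{\"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III}, J. reine angew. Math. 274/275 (1975).

\bibitem[Key82]{Key82} C. D. Keys, \emph{On the decomposition of reducible principal series representations of $p$-adic Chevalley groups}, Pacific J. Math. 101 (1982).

\bibitem[Kot86]{Kot86} R. Kottwitz, \emph{Base change for unit elements of Hecke algebras}, Compos. Math. 60 (1986).

\bibitem[Lab99]{Lab99} J.-P. Labesse, \emph{Cohomologie, stabilisation et changement de base}, Ast\'erisque 257 (1999).

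\bibitem[LS19]{LS19} J.-P. Labesse, J. Schwermer, \emph{Central morphisms and cuspidal automorphic representations}, J. Number Theory 205 (2019).

\bibitem[LL02]{LL02} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[VL18]{VL18} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).

\bibitem[Lem17]{Lem17} B. Lemaire, \emph{Caract\`eres tordus des repr\'esentations admissibles}, in Ast\'erisque 386 (2017).

\bibitem[Li22]{Li22} Q. Li, \emph{Compatibility of semisimple local Langlands parameters with parahoric Satake parameters}, arXiv preprint (2022).

\bibitem[LH23]{LH23} S. D. Li-Huerta, \emph{Local-global compatibility over function fields}, arXiv:2301.09711.

\bibitem[LV07]{LV07} E. Lindenstrauss, A. Venkatesh, \emph{Existence and Weyl's law for spherical cusp forms}, Geom. Funct. Anal. 17 (2007).

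\bibitem[MW95]{MW95} C. M{\oe}glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem[OAI26]{OAI26} OpenAI, \emph{The restricted geometric Langlands equivalence in positive characteristic}, preprint (2026). Cited from memory and not used in any proof.

\bibitem[Rod75]{Rod75} F. Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Lecture Notes in Math. 466 (1975).

\bibitem[Spr66]{Spr66} T. A. Springer, \emph{Some arithmetical results on semi-simple Lie algebras}, Publ. Math. IH\'ES 30 (1966).

\bibitem[SS70]{SS70} T. A. Springer, R. Steinberg, \emph{Conjugacy classes}, Lecture Notes in Math. 131 (1970).

\bibitem[Ste65]{Ste65} R. Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965).

\end{thebibliography}

\end{document}
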